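\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\diff}{\mathrm{Diff}(\C^{n},0)}
\newcommand{\diffh}{\widehat{\mathrm{Diff}}(\C^{n},0)}
\newcommand{\diffo}{\widehat{\mathrm{Diff}}_{1}(\C^{n},0)}
\newcommand{\vf}{\hat{\mathfrak X}_{1}(\C^{n},0)}
\newcommand{\g}{{\mathfrak g}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}

\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\begin{document}

\title{Growth of groups of local diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
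\thanks{MSC class. Primary: 37C85, 20F69; Secondary: 32H50, 37F75, 17B66}
\thanks{Keywords: local diffeomorphism, growth of groups, intersection multiplicity}
\maketitle

\section*{Abstract}
We prove that a finitely generated group of local biholomorphisms, or of formal diffeomorphisms, in any dimension is either virtually nilpotent or of exponential growth. This answers Milnor's question on growth for such groups.

It follows that every group of subexponential growth is finite dimensional and has uniformly bounded local intersection multiplicities. We also rule out intermediate growth for holonomy groups of analytic foliations and for groups of analytic diffeomorphisms with a finite orbit.

\section{Introduction}
We study how the growth of a group of local diffeomorphisms restricts its structure and its action on intersection multiplicities. Given a group $G$ with a finite generating set, let $\gamma(r)$ be the number of elements of word length at most $r$. The sequence $r^{-1}\log \gamma(r)$ converges. The growth of $G$ is {\it exponential} if the limit is positive and {\it subexponential} otherwise. Milnor \cite{Milnor:problem} asked whether subexponential growth is always polynomial. This is so in two classical cases.
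\begin{teo}[Milnor \cite{Milnor}, Wolf \cite{Wolf}, Tits \cite{Tits}]
\label{teo:mwt}
Let $G$ be a finitely generated group that is virtually solvable or contained in $\mathrm{GL}(n,\C)$. Then $G$ is virtually nilpotent or has exponential growth.
\end{teo}
Polynomial growth is equivalent to virtual nilpotence \cite{Gromov}. In general Milnor's question has a negative answer, since Grigorchuk constructed groups of intermediate growth \cite{Grigorchuk}.

Let $\diff$ be the group of germs of biholomorphism fixing $0 \in \C^{n}$ and let $\diffh$ be its formal completion. The intersection multiplicity of two ideals ${\mathfrak a}$, ${\mathfrak b}$ of $\hat{\mathcal O}_{n}=\C[[z_1,\ldots,z_n]]$ is $({\mathfrak a},{\mathfrak b})=\dim_{\C}\hat{\mathcal O}_{n}/({\mathfrak a}+{\mathfrak b})$. A subgroup $G$ of $\diffh$ has the {\it uniform intersection property} if
\[ \{ (\phi^{*}({\mathfrak a}),{\mathfrak b}) : \phi \in G \} \]
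is a finite subset of ${\mathbb Z}_{\geq 0} \cup \{\infty\}$ for all ${\mathfrak a}$ and ${\mathfrak b}$. The study of this property began with Arnold's work on cyclic groups \cite{Arnold}. It was continued by Seigal and Yakovenko for abelian groups \cite{SY} and by Binyamini for Lie groups \cite{Binyamini}. Rib\'on unified these results by means of the {\it finite dimensional} groups, those whose Zariski-closure in $\diffh$ has finite dimension.
\begin{teo}[{\cite[Theorems 1.5 and 1.6]{Ribon}}]
\label{teo:ribon}
Finitely generated virtually nilpotent subgroups of $\diffh$ are finite dimensional. Finite dimensional subgroups have the uniform intersection property.
\end{teo}
Thus polynomial growth forces both properties. Exponential growth does not: the metabelian group generated by $(x,y(1+x))$ and $(x,y+x^{2})$ has neither of them (cf. \cite[section 4.1]{Ribon} and \cite[Main Theorem]{Ribon2}). We show that there is nothing in between.
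\begin{teo}
\label{teo:main}
Let $n \geq 1$ and let $G$ be a finitely generated subgroup of $\diffh$. Then either $G$ is virtually nilpotent or $G$ has exponential growth.
\end{teo}
\begin{teo}
\label{teo:ui}
A finitely generated subgroup of $\diffh$ of subexponential growth is finite dimensional and has the uniform intersection property.
\end{teo}
Theorem \ref{teo:main} also has global consequences.
\begin{cor}
\label{cor:global}
A finitely generated group $G$ has polynomial or exponential growth in each of the following cases:
\begin{itemize}
\item $G$ is a group of real analytic diffeomorphisms of a connected manifold, or of biholomorphisms of a connected complex manifold, and it has a finite orbit.
\item $G$ is the holonomy group of a leaf of a transversely real analytic or transversely holomorphic foliation of any codimension.
\end{itemize}
\end{cor}

Let us compare Theorem \ref{teo:main} with earlier work. Navas proved the same alternative for groups of $C^{1+\alpha}$ diffeomorphisms of the interval \cite{Navas}, by methods of real one dimensional dynamics. In arbitrary dimension, a group of diffeomorphisms tangent to the identity is residually nilpotent. So if it is not nilpotent, it grows at least like $e^{\sqrt{r}}$ by theorems of Grigorchuk \cite{Grigorchuk:gap} and Lubotzky-Mann \cite{LM}. We know of no better general bound in the literature. Theorem \ref{teo:main} would follow from the Tits alternative for $\diffh$, which is an open problem \cite[Problem 6.1]{CD}. We do not solve that problem, and our proof does not produce free subgroups or free subsemigroups.

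Since a divergent series has no dynamics, the ping-pong arguments behind Theorem \ref{teo:mwt} are not available. We count words directly. The essential case is that of a non-solvable group of elements tangent to the identity, and it is treated in three steps.
\begin{itemize}
\item We replace the order of tangency with a {\it depth function}, for which brackets are non-degenerate up to a bounded error (Theorem \ref{teo:depth}). It comes from a simple quotient of the Lie algebra of the group at the generic point.
\item We construct words of depth about $w$ and length at most $w^{1.9}$, whose infinitesimal generators can be multiplied, to first order, by any element of a very large set of integers (Proposition \ref{pro:probes}).
\item Suppose that a ball contains $\exp(w^{1.92})$ elements that are distinct at depth $w$. We concatenate $M$ of them, with $M$ a small power of $w$, and insert the previous words at the junctions. The inserted words record the partial products, so the number of resulting elements is almost the $M$th power of the initial one, at almost no extra length (Proposition \ref{pro:jump}). The losses are summable when the procedure is iterated.
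\end{itemize}
It is essential that the exponent $1.9$ is less than $2$. That commutators can reach depth $w$ with subquadratic length was discovered by Elkasapy and Thom \cite{ET} for free groups, and Kuperberg exploited it in the Solovay-Kitaev algorithm \cite{Kuperberg}. We use the simplest instance of their phenomenon. The third step borrows the averaging argument behind Han's inequality \cite{Han} and the idea of universal hashing \cite{CW}.

\section{Depth functions}
\subsection{Formal diffeomorphisms and vector fields}
\begin{defi}
Let ${\mathfrak m}$ be the maximal ideal of $\hat{\mathcal O}_{n}$. We write $\diffo$ for the group of formal diffeomorphisms with identity linear part, and $\vf$ for the Lie algebra of formal vector fields with coefficients in ${\mathfrak m}^{2}$. The {\it order} $\ord X$ of $X \in \vf$ is the supremum of the $k$ such that the coefficients of $X$ lie in ${\mathfrak m}^{k+1}$.
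\end{defi}
We have $\ord [X,Y] \geq \ord X+\ord Y$. All series below converge in the Krull (${\mathfrak m}$-adic) topology. We identify $g \in \diffo$ with the operator $f \mapsto f \circ g^{-1}$ of $\hat{\mathcal O}_{n}$. Its logarithm $\log g$ belongs to $\vf$, and $\log$ is a bijection. We write ${}^{g}X=(\Ad g)X=gXg^{-1}$, so that $\log (gg'g^{-1})={}^{g}\log g'$ and
\begin{equation}
\label{equ:ad}
\Ad g=\sum_{k \geq 0}\frac{(\ad \log g)^{k}}{k!}, \qquad
\ad \log g=\sum_{k \geq 1}\frac{(-1)^{k-1}}{k}(\Ad g-Id)^{k}.
\end{equation}
Let $[g,g']=gg'g^{-1}g'^{-1}$. By the Baker-Campbell-Hausdorff formula, the differences $\log (gg')-\log g-\log g'$ and $\log [g,g']-[\log g,\log g']$ are sums of rational multiples of terms
\begin{equation}
\label{equ:bch}
\ad Z_{1} \cdots \ad Z_{s}\,[\log g,\log g'], \qquad Z_{i} \in \{\log g,\log g'\},
\end{equation}
with $s \geq 0$ in the first case and $s \geq 1$ in the second.
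\begin{defi}
Given a subgroup $G$ of $\diffo$, let $L(G)$ be the Krull closure of the complex vector space spanned by $\log G$.
\end{defi}
\begin{rem}
\label{rem:der}
The space $L(G)$ is invariant by $\Ad G$, so it is a Lie algebra by (\ref{equ:ad}). Let $G^{(k)}$ be the $k$th derived group of $G$. By (\ref{equ:bch}), $L(G^{(1)})$ lies in the Krull closure of $[L(G),L(G)]$. In particular $\ord \geq 2^{k}$ on $L(G^{(k)})$.
\end{rem}

\subsection{Definition of depth}
\begin{defi}
\label{def:depth}
Let $G$ be a subgroup of $\diffo$ and $\g=L(G)$. A {\it depth function} for $G$ is a map $\nu:\g \to [1,\infty]$, not identically $\infty$, such that:
\begin{enumerate}
\item[(D1)] For $X,Y \in \g$ and $\lambda \in \C^{*}$ we have $\nu(\lambda X)=\nu(X)$,
\[ \nu(X+Y) \geq \min(\nu(X),\nu(Y)), \qquad \nu([X,Y]) \geq \nu(X)+\nu(Y). \]
Moreover $\nu \geq \ord -C$ for some constant $C$.
\item[(D2)] There are a finite set $\Sigma \subset G$ and a constant $\kappa$ such that for all $X,Y \in \g$ some $h \in \Sigma$ satisfies
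\[ \nu([X,[X,{}^{h}Y]]) \leq 2\nu(X)+\nu(Y)+\kappa . \]
\end{enumerate}
We put $\nu(g)=\nu(\log g)$ for $g \in G$. For $l \in {\mathbb R}$ we define $\g_{l}=\{X \in \g:\nu(X) \geq l\}$ and $G_{l}=\{g \in G:\nu(g) \geq l\}$.
\end{defi}
The inequality $\nu \geq \ord -C$ makes the subspaces $\g_{l}$ Krull closed. Hence (D1), (\ref{equ:ad}) and (\ref{equ:bch}) give the following rules.
\begin{lem}
\label{lem:rules}
Suppose that $\nu$ satisfies (D1). Let $g,g' \in G$ and $X \in \g$.
\begin{enumerate}
\item[(a)] ${}^{g}X-X=[\log g,X]+R$ with $\nu(R) \geq \nu([\log g,X])+\nu(g)$. Thus $\nu({}^{g}X)=\nu(X)$ and
\[ \nu({}^{g}X-X)=\nu([\log g,X]) \geq \nu(g)+\nu(X). \]
\item[(b)] $\log(gg')=\log g+\log g'+R$ with $\nu(R) \geq \nu(g)+\nu(g')$.
\item[(c)] $\log[g,g']=[\log g,\log g']+R$ with
\[ \nu(R) \geq \nu([\log g,\log g'])+\min(\nu(g),\nu(g')). \]
Thus $\nu([g,g'])=\nu([\log g,\log g'])$.
\end{enumerate}
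In particular every $G_{l}$ is a normal subgroup of $G$.
\end{lem}
\begin{rem}
The element $h$ in (D2) also satisfies
\begin{equation}
\label{equ:bd}
\nu([X,{}^{h}Y]) \leq \nu(X)+\nu(Y)+\kappa .
\end{equation}
\end{rem}

\subsection{Simple Lie algebras of vector fields}
A Lie algebra over a discrete field is {\it linearly compact} if it is a topological Lie algebra whose underlying space is a product of lines. We need Cartan's classification. Let ${\mathsf W}_{m}$, ${\mathsf S}_{m}$, ${\mathsf H}_{m}$ and ${\mathsf K}_{m}$ be the Lie algebras of all, divergence free, Hamiltonian and contact formal vector fields in $m$ variables. We take $m \geq 2$ for ${\mathsf S}_{m}$ and $m \geq 3$ for ${\mathsf K}_{m}$. Over any field of characteristic $0$ these algebras have no non-trivial closed ideals.
\begin{teo}[Cartan \cite{Cartan}, cf. \cite{Guillemin}, \cite{CK}]
\label{teo:cartan}
Consider an infinite dimensional linearly compact Lie algebra over $\C$ having a maximal open subalgebra that contains no non-zero ideal. Then it is isomorphic to ${\mathsf W}_{m}$, ${\mathsf S}_{m}$, ${\mathsf H}_{m}$ or ${\mathsf K}_{m}$, or to the extension of ${\mathsf S}_{m}$ or ${\mathsf H}_{m}$ by the Euler vector field.
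\end{teo}
\begin{lem}
\label{lem:sandwich}
Let ${\mathfrak S}$ be a finite dimensional simple Lie algebra, or one of ${\mathsf W}_{m}$, ${\mathsf S}_{m}$, ${\mathsf H}_{m}$, ${\mathsf K}_{m}$, over a field of characteristic $0$. If $x \in {\mathfrak S}$ satisfies $(\ad x)^{2}=0$, then $x=0$.
\end{lem}
\begin{proof}
Suppose $x \neq 0$. In the finite dimensional case the Jacobson-Morozov theorem gives $f$ with $[x,[x,f]]=-2x$, a contradiction.

In the other cases consider the standard grading ${\mathfrak S}=\prod_{d \geq -\mu}{\mathfrak S}_{d}$, where $\mu=2$ for ${\mathsf K}_{m}$ and $\mu=1$ otherwise. The lowest homogeneous component of $x$ has the same property as $x$, so we can suppose $x \in {\mathfrak S}_{d}$. If $d>-\mu$, there is $u \in {\mathfrak S}_{-1}$ with $[u,x] \neq 0$. The map $\exp(\ad u)$ is an automorphism of $\bigoplus {\mathfrak S}_{d}$. Hence the lowest component of $\exp(\ad u)x$ is a non-zero element with the same property and smaller degree. So we can suppose $x \in {\mathfrak S}_{-\mu}$.

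If $\mu=1$, then $x$ is a constant vector field. Let $\lambda$ be a linear form with $x(\lambda) \neq 0$. The algebra contains a field $\lambda^{2}x'$ with $x' \neq 0$ constant: take $x'(\lambda)=0$ for ${\mathsf S}_{m}$, and take the Hamiltonian field of $\lambda^{3}$ for ${\mathsf H}_{m}$. This field is not killed by $(\ad x)^{2}$. In the contact case $x$ is a multiple of the Reeb field $\partial/\partial t$, and $(\ad x)^{2}$ does not kill the field with generating function $t^{2}$.
\end{proof}

\subsection{Existence of depth functions}
\begin{teo}
\label{teo:depth}
Let $\Gamma$ be a countable non-solvable subgroup of $\diffo$. Then some derived group $G=\Gamma^{(k)}$ has a depth function.
\end{teo}
\begin{proof}
{\it The generic point.} Let $F$ be the completion of the field of fractions of $\hat{\mathcal O}_{n}$ for the ${\mathfrak m}$-adic valuation $\val$. The valuation and the derivations $\partial_{i}=\partial/\partial z_{i}$ extend to an algebraic closure $\overline{F}$. This field has the cardinality of the continuum, so it is abstractly isomorphic to $\C$.

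We have $\val(\partial_{i}f) \geq \val f-1$ on $F$. Let $F'$ be a finite extension of $F$, with basis $(b_{j})$. Since $F$ is complete, $\val(\sum f_{j}b_{j})$ differs from $\min \val f_{j}$ by a bounded amount. Let ${\mathcal D}=\overline{F}[\partial_{1},\ldots,\partial_{n}]$ be the ring of differential operators, which is left noetherian. It follows that for $Q \in {\mathcal D}$ there is a constant $C_{Q,F'}$ such that
\begin{equation}
\label{equ:bounded}
\val(Qf) \geq \val f-C_{Q,F'} \qquad \text{for all } f \in F'.
\end{equation}
An element $P=(Q_{1},\ldots,Q_{n})$ of ${\mathcal D}^{n}$ acts on vector fields by $P(\sum f_{i}\partial_{i})=\sum Q_{i}f_{i}$, and
\begin{equation}
\label{equ:cont}
\val P(X) \geq \ord X-C_{P} \qquad \text{for all } X \in \vf .
\end{equation}

Let ${\mathsf W}_{n}$ be the algebra of formal vector fields in new variables $x_{1},\ldots,x_{n}$ over the discrete field $\overline{F}$. The Taylor expansion
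\[ \Theta\Bigl(\sum_{i} f_{i}\partial_{i}\Bigr)=\sum_{i,\alpha}\frac{\partial^{\alpha}f_{i}}{\alpha!}\,x^{\alpha}\frac{\partial}{\partial x_{i}} \]
is a morphism of complex Lie algebras from $\vf$ to ${\mathsf W}_{n}$. It identifies the continuous dual of ${\mathsf W}_{n}$ with ${\mathcal D}^{n}$.

Let ${\mathfrak P}_{k}$ be the closed $\overline{F}$-span of $\Theta(L(\Gamma^{(k)}))$. It is a subalgebra, and it is non-zero since $\Gamma$ is not solvable. By (\ref{equ:cont}) it is also the closed span of $\Theta(\log \Gamma^{(k)})$. The annihilators of the ${\mathfrak P}_{k}$ form an increasing sequence of left submodules of ${\mathcal D}^{n}$. Hence ${\mathfrak P}_{k}$ equals a fixed algebra ${\mathfrak P}$ for all $k \geq k_{0}$. By Remark \ref{rem:der} and (\ref{equ:cont}), $[{\mathfrak P},{\mathfrak P}]$ is dense in ${\mathfrak P}$.

\smallskip
{\it A simple quotient.} The elements of ${\mathfrak P}$ that vanish to high order at $x=0$ form a proper open subalgebra. Take a maximal subalgebra containing it, and divide ${\mathfrak P}$ by the largest ideal inside that subalgebra. The quotient is non-zero and has dense derived algebra. If it is finite dimensional, it has a simple quotient. Otherwise Theorem \ref{teo:cartan} applies, and the two extensions by the Euler field are excluded. In either case ${\mathfrak P}$ has a continuous quotient ${\mathfrak S}$ as in Lemma \ref{lem:sandwich}. Let $\pi:L(\Gamma^{(k_{0})}) \to {\mathfrak S}$ be the induced morphism.

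Choose a topological basis $(e_{i})$ of ${\mathfrak S}$ with rational structure constants, homogeneous if $\dim {\mathfrak S}=\infty$. The $i$th coordinate of $\pi(X)$ equals $P_{i}(X)$ for some $P_{i} \in {\mathcal D}^{n}$, and
\begin{equation}
\label{equ:struct}
P_{i}([X,Y])=\sum_{j,l}c_{jl}^{i}\,P_{j}(X)P_{l}(Y),
\end{equation}
where the sum is finite for each $i$. By noetherianity, finitely many $P_{1},\ldots,P_{r}$ generate the left ${\mathcal D}$-module spanned by all the $P_{i}$. Define
\[ \nu_{0}(X)=\min_{1 \leq j \leq r}\val P_{j}(X). \]
The values $P_{1}(X),\ldots,P_{r}(X)$ lie in a fixed finite extension of $F$. So (\ref{equ:bounded}) gives constants $C_{i}$ such that
\begin{equation}
\label{equ:all}
\val P_{i}(X) \geq \nu_{0}(X)-C_{i} \qquad \text{for all } i \text{ and } X .
\end{equation}
By (\ref{equ:struct}) we get $\nu_{0}([X,Y]) \geq \nu_{0}(X)+\nu_{0}(Y)-C_{0}$ for some $C_{0}$. We put $\nu=\nu_{0}-C_{0}$. It satisfies (D1), by (\ref{equ:cont}). By Remark \ref{rem:der} there is $k \geq k_{0}$ such that $\nu \geq 1$ on $\g=L(G)$, where $G=\Gamma^{(k)}$. Since ${\mathfrak P}_{k}={\mathfrak P}$, the span of $\pi(\log G)$ is dense in ${\mathfrak S}$. In particular $\nu \not\equiv \infty$ on $\g$.

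\smallskip
{\it Proof of (D2).} Let $A_{1},A_{2},\ldots$ enumerate the operators
\[ \ad(\log h_{1}) \cdots \ad(\log h_{s}), \qquad s \geq 0, \ h_{i} \in G . \]
We claim that there is $N$ such that for all $X,Y \in \g$ some $j \leq N$ satisfies
\begin{equation}
\label{equ:claim}
\nu([X,[X,A_{j}Y]]) \leq 2\nu(X)+\nu(Y)+N .
\end{equation}
Suppose that for every $N$ there is a counterexample $(X_{N},Y_{N})$. Both vector fields have finite depth. Fix a non-principal ultrafilter on ${\mathbb N}$. Consider the ring of sequences in $\overline{F}$ whose valuations do not tend to $-\infty$ along it. Its quotient by the sequences whose valuations tend to $+\infty$ is a field $\Lambda$ containing $\overline{F}$. Let ${\mathfrak S}_{\Lambda}=\prod \Lambda e_{i}$ be the algebra of the same type as ${\mathfrak S}$ over $\Lambda$.

Choose $\alpha_{N},\beta_{N} \in \overline{F}$ with valuations $\nu_{0}(X_{N})$ and $\nu_{0}(Y_{N})$. By (\ref{equ:all}), the sequences $(P_{i}(X_{N})/\alpha_{N})_{N}$ and $(P_{i}(Y_{N})/\beta_{N})_{N}$ are the coordinates of two elements $x$ and $y$ of ${\mathfrak S}_{\Lambda}$. They are non-zero by the definition of $\nu_{0}$. The operators $A_{j}$ act on ${\mathfrak S}_{\Lambda}$ through $\pi$. The failure of (\ref{equ:claim}), together with (\ref{equ:struct}) and (\ref{equ:all}), gives $[x,[x,A_{j}y]]=0$ for every $j$. The $\Lambda$-span of $\pi(\log G)$ is dense in ${\mathfrak S}_{\Lambda}$. So the closed span of the $A_{j}y$ is a non-zero ideal, and it equals ${\mathfrak S}_{\Lambda}$. Hence $(\ad x)^{2}=0$, contradicting Lemma \ref{lem:sandwich}. The claim is proved.

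Finally, $\Ad h-Id$ raises the depth by at least $1$ for $h \in G$. By truncating the second series in (\ref{equ:ad}) we find, for each $j \leq N$, a finite linear combination $A_{j}'$ of operators $\Ad h$ such that $\nu(A_{j}Y-A_{j}'Y) \geq \nu(Y)+N+1$ for all $Y \in \g$. Then (\ref{equ:claim}) holds with $A_{j}'$ in place of $A_{j}$, and hence with one of the operators $\Ad h$ occurring in $A_{j}'$. This is (D2) with $\kappa=N$.
\end{proof}

\section{Short words of large depth}
\label{sec:short}
In sections \ref{sec:short} and \ref{sec:count} we fix a group $G$ with a depth function $\nu$, and $\Sigma$, $\kappa$ as in (D2). Since $\nu \not\equiv \infty$, there is $g_{0} \in G$ of finite depth. We enlarge $\kappa$ so that $\kappa \geq \nu(g_{0})$. Let $J$ be the group generated by $\Sigma \cup \{g_{0}\}$ and let $|\cdot|$ be the corresponding word length. Implied constants, and the meaning of ``large'', depend only on these data.
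\begin{lem}
\label{lem:deep}
Let $\beta=\log 8/\log 3<1.893$. For every real $m \geq 1$ there is $y \in J$ such that
\[ m \leq \nu(y) \leq m+\kappa(2+\log_{3}m) \qquad \text{and} \qquad |y|=O(m^{\beta}). \]
\end{lem}
\begin{proof}
Write $e(m)=\kappa(2+\log_{3}m)$. Fix $m_{0} \geq 3$ such that $m/3-2e(m/3)>\kappa$ for $m>m_{0}$.

If $g \in J$ has finite depth, then (\ref{equ:bd}) and Lemma \ref{lem:rules}(c) give $h \in \Sigma$ such that the depth of $[g,hg_{0}h^{-1}]$ lies in $[\nu(g)+1,\nu(g)+2\kappa]$. Starting from $g_{0}$, we obtain elements of bounded length that settle the cases $m \leq m_{0}$.

Let $m>m_{0}$. By induction, take an element $a$ for the parameter $m/3$. The number $m'=m-2\nu(a)$ satisfies $\kappa<m' \leq m/3$. Take an element $b_{0}$ for the parameter $m'$. Apply (D2) to $X=\log a$ and $\log b_{0}$, and let $b=hb_{0}h^{-1}$. We define
\[ y=[a,bab^{-1}]=a\,bab^{-1}\,a^{-1}\,ba^{-1}b^{-1}. \]
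By Lemma \ref{lem:rules}(a),
\[ [X,{}^{b}X]=-[X,[X,\log b]]+R, \qquad \nu(R) \geq 2\nu(a)+2\nu(b). \]
Since $\nu(b)>\kappa$, the remainder is deeper than the main term. By Lemma \ref{lem:rules}(c), $\nu(y)$ lies between $2\nu(a)+\nu(b)$ and $2\nu(a)+\nu(b)+\kappa$. Hence
\[ m \leq \nu(y) \leq m+e(m')+\kappa \leq m+e(m). \]
Moreover $|y| \leq 4|a|+4|b_{0}|+8$. So $|y|+2 \leq 8\max(|a|+2,|b_{0}|+2)$, and the bound on the length follows by induction.
\end{proof}
Next we rescale infinitesimal generators without taking large powers.
\begin{defi}
Let $T$ be a finite set of positive integers. A {\it $T$-family} with {\it direction} $Z \in \g$, {\it precision} $\sigma$ and {\it cost} $\ell$ is a family $(z_{t})_{t \in T}$ in $J$ such that $0<\sigma \leq \nu(Z)<\infty$ and
\[ \nu(\log z_{t}-tZ) \geq \nu(Z)+\sigma, \qquad |z_{t}| \leq \ell \qquad \text{for all } t \in T . \]
Its {\it depth} is $\nu(Z)$.
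\end{defi}
\begin{lem}
\label{lem:families}
Consider a $T$-family and a $T'$-family of precision $\sigma>\kappa$, depths $d$, $d'$ and costs $\ell$, $\ell'$.
\begin{enumerate}
\item[(i)] There is a $TT'$-family of precision $\sigma-\kappa$ and cost $2\ell+2\ell'+4$ whose depth lies in $[d+d',d+d'+\kappa]$. Here $TT'$ is the set of products $tt'$.
\item[(ii)] Let $T''$ be a set of positive integers that are sums of at most $s$ elements of $T$. There is a $T''$-family of precision $\sigma$, cost $s\ell$ and depth $d$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(z_{t})$ and $(z'_{t'})$ be the families and $Z$, $Z'$ their directions. Choose $h \in \Sigma$ such that $\nu([Z,{}^{h}Z']) \leq d+d'+\kappa$. By Lemma \ref{lem:rules}(c) and $\min(d,d') \geq \sigma$,
\[ \log [z_{t},hz'_{t'}h^{-1}] \equiv tt'\,[Z,{}^{h}Z'] \mod \g_{d+d'+\sigma}. \]
This proves (i). For (ii) we multiply elements of the family and use Lemma \ref{lem:rules}(b).
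\end{proof}
From now on $w$ is a large real number, logarithms are natural, and
\begin{equation}
\label{equ:par}
\omega=\lceil \log^{2}w \rceil, \qquad B=w^{0.94}, \qquad E=w^{1.92}, \qquad M=\lceil w^{0.005} \rceil .
\end{equation}
\begin{pro}
\label{pro:probes}
There is a finite set $T$ of at least $e^{B}$ positive integers with the following property. For every $k \in [w,w\log^{4}w]$ there are $Y_{k} \in \g$ and elements $y_{k,t} \in J$, for $t \in T$, such that
\[ k \leq \nu(Y_{k}) \leq k+\frac{\omega}{2}, \qquad
\nu(\log y_{k,t}-tY_{k}) \geq k+2\omega, \qquad |y_{k,t}| \leq w^{1.9}-2 . \]
\end{pro}
\begin{proof}
Let $u$ be given by Lemma \ref{lem:deep} for $m=4\omega$. Then $(u,u^{2})$ is a $\{1,2\}$-family of precision $4\omega$. Apply Lemma \ref{lem:families}(i) to the family and itself, and repeat this until it has been done $r_{1}$ times, where $r_{1}$ is minimal with $2^{r_{1}} \geq \log_{2}w$. The resulting set of multipliers contains all the powers of $2$ up to $w$. Binary expansions and Lemma \ref{lem:families}(ii) then give a $\{1,\ldots,\lfloor w \rfloor\}$-family whose depth and cost are at most $(\log w)^{O(1)}$.

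Starting from this family, perform the same doubling $r_{2}$ times, where $2B \leq 2^{r_{2}}<4B$. The new set $T$ of multipliers consists of the products of $2^{r_{2}}$ integers in $[1,w]$. The first $2^{r_{2}}$ primes are less than $w$, and $T$ contains the product of any subset of them. Hence $\# T \geq 2^{2B} \geq e^{B}$. The $T$-family has depth $d \leq B(\log w)^{O(1)} \leq w/2$ and cost at most $B^{2}(\log w)^{O(1)}$. Its precision is $4\omega-\kappa(r_{1}+r_{2}) \geq 3\omega$.

Let $y$ be given by Lemma \ref{lem:deep} for $m=k-d$. We regard it as a $\{1\}$-family of precision $3\omega$ and combine it with the $T$-family by Lemma \ref{lem:families}(i). We obtain a $T$-family of precision $2\omega$ whose depth lies in $[k,k+O(\log w)]$. Its cost is at most $(w^{\beta}+w^{1.88})(\log w)^{O(1)} \leq w^{1.9}-2$.
\end{proof}

\section{Counting words}
\label{sec:count}
Our goal in this section is the following result.
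\begin{teo}
\label{teo:exp}
The group $J$ has exponential growth.
\end{teo}

\subsection{Information and entropy}
Let $\Xi$ be a finite set with the uniform probability. A random variable is a function of $\xi \in \Xi$. We say that $\mathcal F$ {\it determines} $\mathcal G$ if $\mathcal G$ is a function of $\mathcal F$.
\begin{defi}
Given random variables $X$ and $\mathcal F$, the {\it conditional information} is the function
\[ \imath(X|{\mathcal F})(\xi)=-\log {\mathbb P}\bigl(X=X(\xi) \,\big|\, {\mathcal F}={\mathcal F}(\xi)\bigr). \]
Its expectation is the {\it conditional entropy} $H(X|{\mathcal F})$.
\end{defi}
We have $0 \leq \imath(X|{\mathcal F}) \leq \log \#\Xi$, and the chain rule
\[ \imath(X,X'|{\mathcal F})=\imath(X|{\mathcal F})+\imath(X'|{\mathcal F},X) \]
holds pointwise. Entropy is subadditive and decreases under further conditioning \cite[Chapter 2]{CT}. The latter property has a pointwise version.
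\begin{lem}
\label{lem:info}
If $\mathcal F$ determines $\mathcal G$, then $\imath(X|{\mathcal F}) \leq \imath(X|{\mathcal G})+\theta$ for a function $\theta \geq 0$ with $\E\,\theta \leq 1$.
\end{lem}
\begin{proof}
Let $\theta=\exp(\imath(X|{\mathcal F})-\imath(X|{\mathcal G}))$. The inequality holds since $s \leq e^{s}$. The mean of $\theta$ on a level set of $\mathcal F$ is the sum of ${\mathbb P}(X=x|{\mathcal G})$ over the values $x$ taken by $X$ on that set. So it is at most $1$.
\end{proof}

\subsection{Recording partial products}
We keep the parameters (\ref{equ:par}) and measure depth in units of $\omega$. For $j \in {\mathbb Z}$ we write $G[j]=G_{j\omega}$ and $\g[j]=\g_{j\omega}$. These are all of $G$ and $\g$ when $j \leq 0$. We put
\[ U=2\Bigl\lceil \frac{w}{2M\omega} \Bigr\rceil, \qquad q=MU, \qquad \text{so that} \quad w \leq q\omega \leq 2w . \]
\begin{pro}
\label{pro:signal}
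Suppose $\log \#\Xi \leq 2ME$. Let $I$ be a random variable. Let $p_{1},\ldots,p_{M}$ be random elements of $G$ whose classes modulo $G[q]$ jointly determine $\xi$. Let $K \geq 2q$ be an integer with $(K+2q)\omega \leq w\log^{4}w$. Then there are non-random elements $y_{1},\ldots,y_{M} \in J \cap G[K]$, of length at most $w^{1.9}$, such that
\[ S=\sum_{a=1}^{M}{}^{p_{a}}\log y_{a} \mod \g[K+2q] \]
satisfies
\[ H(S|I) \geq \frac{H(\xi|I)}{16\,\#\Sigma \,\log w}-Mw . \]
\end{pro}
\begin{proof}
Let $Z_{a,j}$ be the class of $p_{a}$ modulo $G[j]$.

\smallskip
{\it Step 1. Choice of the positions.} Given ${\mathcal B} \subset \{1,\ldots,M\}$, an integer $v$ and $a \in {\mathcal B}$, we write
\[ {\mathcal F}_{a}=\bigl(I,(Z_{b,v+U})_{b \in {\mathcal B} \setminus \{a\}}\bigr). \]
Let $v_{m}=q+(M-m)U$ for $1 \leq m \leq M$. Let $\varphi(m)$ be the average of $H(Z_{a,v_{m}}|{\mathcal F}_{a})$, with $v=v_{m}$, over all sets $\mathcal B$ with $m$ elements and all $a \in {\mathcal B}$.

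For any permutation $\tau$ of $\{1,\ldots,M\}$, the variables $Z_{\tau(m),v_{m}}$ jointly determine $\xi$. Since $v_{i} \geq v_{m}+U$ for $i<m$, the chain rule gives
\[ H(\xi|I) \leq \sum_{m=1}^{M}H\bigl(Z_{\tau(m),v_{m}} \,\big|\, I,(Z_{\tau(i),v_{m}+U})_{i<m}\bigr). \]
Averaging over $\tau$ we get $H(\xi|I) \leq \sum_{m}\varphi(m)$. Since $\sum_{m \leq M} 1/m \leq \log w$, some $m$ satisfies $m\varphi(m) \geq H(\xi|I)/\log w$. Thus we can fix $\mathcal B$ and $v \leq 2q-U$ such that
\[ \sum_{a \in {\mathcal B}}H(Z_{a,v}|{\mathcal F}_{a}) \geq \frac{H(\xi|I)}{\log w}. \]
We expand each term by the chain rule and separate even and odd indices. There is a parity such that the set ${\mathcal J}$ of integers $0 \leq j<v$ of that parity satisfies
\begin{equation}
\label{equ:han}
\sum_{a \in {\mathcal B}}\sum_{j \in {\mathcal J}}H(Z_{a,j+1}|{\mathcal F}_{a},Z_{a,j}) \geq \frac{H(\xi|I)}{2\log w}.
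\end{equation}

\smallskip
{\it Step 2. Choice of the inserted words.} For each $a \in {\mathcal B}$ choose
\[ k_{a} \in \{K,K+2,\ldots,K+U-2\}, \qquad h_{a} \in \Sigma, \qquad t_{a} \in T . \]
All these choices are uniform, mutually independent and independent of $\xi$. With the notation of Proposition \ref{pro:probes}, we define
\[ y_{a}=h_{a}\,y_{k_{a}\omega,t_{a}}\,h_{a}^{-1}, \qquad X_{a}={}^{h_{a}}Y_{k_{a}\omega}. \]
We put $y_{a}=Id$ for $a \notin {\mathcal B}$. We will prove the required bound on average over the choices. Information and entropy are always computed with the choices fixed, and $\E$ denotes the mean over $\xi$.

Let $D$ run through the integers of $[K,K+2q-2]$ such that $D-K$ has the parity chosen in Step 1. Let $S_{D}$ be $S$ modulo $\g[D]$, and let
\[ {\mathcal G}_{D}=\bigl(I,(Z_{a,D-k_{a}})_{a \in {\mathcal B}}\bigr). \]
By Lemma \ref{lem:rules}(a), the term ${}^{p_{a}}\log y_{a}$ modulo $\g[D]$ depends only on $Z_{a,D-k_{a}}$. So ${\mathcal G}_{D}$ determines $S_{D}$, and
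\begin{equation}
\label{equ:chain}
H(S|I) \geq \sum_{D}H(S_{D+2}|I,S_{D}) \geq \sum_{D}H(S_{D+2}|{\mathcal G}_{D}).
\end{equation}

\smallskip
{\it Step 3. The contribution of one level.} Fix $D$ and all the $k_{a}$ and $h_{a}$. Write $j_{a}=D-k_{a}$ and
\[ V_{a}={}^{p_{a}}X_{a} \mod \g[D+2]. \]
It is a function of $Z_{a,j_{a}+2}$ and it does not depend on the $t_{b}$. We have $\log y_{a}-t_{a}X_{a} \in \g[k_{a}+2]$. So if $\xi$ and $\xi'$ give the same value to ${\mathcal G}_{D}$, Lemma \ref{lem:rules}(a) implies
\begin{equation}
\label{equ:linear}
S_{D+2}(\xi)-S_{D+2}(\xi')=\sum_{a \in {\mathcal B}}t_{a}\bigl(V_{a}(\xi)-V_{a}(\xi')\bigr).
\end{equation}
We say that $a \in {\mathcal B}$ is {\it active} if $j_{a} \in {\mathcal J}$. We define
\[ s_{a}=\imath(V_{a}|{\mathcal F}_{a},Z_{a,j_{a}}) \]
if $a$ is active, and $s_{a}=0$ otherwise. If $a$ is active and $b \neq a$, then $j_{b}+2 \leq v+U$. Hence $({\mathcal F}_{a},Z_{a,j_{a}})$ determines ${\mathcal G}_{D}$ and all the $V_{b}$ with $b \neq a$.

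We bound $H(S_{D+2}|{\mathcal G}_{D})$ in two ways. First, let $a$ be active. By (\ref{equ:linear}) and $t_{a} \neq 0$, the variables $S_{D+2}$ and $V_{a}$ determine each other once $({\mathcal F}_{a},Z_{a,j_{a}})$ is given. Thus $s_{a}=\imath(S_{D+2}|{\mathcal F}_{a},Z_{a,j_{a}})$. Applying Lemma \ref{lem:info} for each active $a$, we obtain
\begin{equation}
\label{equ:heavy}
H(S_{D+2}|{\mathcal G}_{D}) \geq \E \max_{a}s_{a}-M .
\end{equation}

Second, let $V$ be the tuple of the $V_{a}$ with $a$ active. If $V(\xi) \neq V(\xi')$, the right hand side of (\ref{equ:linear}) vanishes for a proportion at most $e^{-B}$ of the tuples $t=(t_{a})$. Denoting the mean over $t$ by $\E_{t}$, we have at every point of $\Xi$
\[ \E_{t}\,e^{-\imath(S_{D+2}|{\mathcal G}_{D})} \leq e^{-\imath(V|{\mathcal G}_{D})}+e^{-B}. \]
Jensen's inequality gives
\[ \E_{t}\,\imath(S_{D+2}|{\mathcal G}_{D}) \geq \min(\imath(V|{\mathcal G}_{D}),B)-1 . \]
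Expand $\imath(V|{\mathcal G}_{D})$ by the chain rule. The term corresponding to $V_{a}$ is conditioned on variables determined by $({\mathcal F}_{a},Z_{a,j_{a}})$. By Lemma \ref{lem:info}, $\sum_{a}s_{a} \leq \imath(V|{\mathcal G}_{D})+\theta$ with $\theta \geq 0$ and $\E\,\theta \leq M$. Therefore
\begin{equation}
\label{equ:light}
\E_{t}\,H(S_{D+2}|{\mathcal G}_{D}) \geq \E \min\Bigl(\sum_{a}s_{a},B\Bigr)-M-1 .
\end{equation}

Let $\chi_{a}$ be $1$ if $\sum_{b \neq a}s_{b} \leq B$, and $0$ otherwise. We have
\[ \max_{a}s_{a}+\min\Bigl(\sum_{a}s_{a},B\Bigr) \geq \frac{1}{2}\sum_{a}s_{a}\chi_{a}. \]
Indeed this is clear if $\sum_{a} s_{a} \leq 2B$, and otherwise at most one $\chi_{a}$ is non-zero. The average of (\ref{equ:heavy}) and (\ref{equ:light}) yields
\begin{equation}
\label{equ:level}
\E_{t}\,H(S_{D+2}|{\mathcal G}_{D}) \geq \frac{1}{4}\sum_{a \in {\mathcal B}}\E(s_{a}\chi_{a})-M-1 .
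\end{equation}

\smallskip
{\it Step 4. Averaging over depths and conjugations.} We sum (\ref{equ:level}) over $D$. There are at most $q$ values of $D$, so the total error is at most $(M+1)q \leq Mw$. Each pair $(a,j) \in {\mathcal B} \times {\mathcal J}$ occurs as an active pair $(a,j_{a})$ for exactly one level, namely $D=k_{a}+j \leq K+2q-3$.

Fix such a pair, together with $k_{a}$, $h_{a}$ and $\xi$. This fixes $D$ and $s_{a}$. For every active $b \neq a$ we have
\[ s_{b} \leq \imath(Z_{b,j_{b}+2}|{\mathcal F}_{b},Z_{b,j_{b}}). \]
By the chain rule, the sum of the right hand side over all $j_{b} \in {\mathcal J}$ is at most $\log \#\Xi \leq 2ME$. The $U/2$ possible values of $k_{b}$ give distinct values of $j_{b}$. So the mean of $\sum_{b \neq a}s_{b}$ over the remaining choices is at most
\[ M\,\frac{2ME}{U/2} \leq \frac{4M^{3}\omega E}{w}=O(w^{0.935}\log^{2}w) \leq \frac{B}{2}. \]
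By Markov's inequality, $\chi_{a}=1$ with probability at least $1/2$.

It remains to average $\E\, s_{a}=H(V_{a}|{\mathcal F}_{a},Z_{a,j})$ over $h_{a}$. Write $Y=Y_{k_{a}\omega}$. Suppose that $p,p' \in G$ satisfy ${}^{p}({}^{h}Y) \equiv {}^{p'}({}^{h}Y)$ modulo $\g[k_{a}+j+2]$ for all $h \in \Sigma$. Let $g=p^{-1}p'$. By Lemma \ref{lem:rules}(a) and (\ref{equ:bd}),
\[ (k_{a}+j+2)\omega \leq \min_{h \in \Sigma}\nu([\log g,{}^{h}Y]) \leq \nu(g)+k_{a}\omega+\frac{\omega}{2}+\kappa . \]
Hence $g \in G[j+1]$. In other words, the variables $V_{a}$ obtained for the different values of $h_{a}$ jointly determine $Z_{a,j+1}$. By subadditivity, the average of $\E\, s_{a}$ over $h_{a}$ is at least $H(Z_{a,j+1}|{\mathcal F}_{a},Z_{a,j})/\#\Sigma$.

Combining these estimates with (\ref{equ:chain}) and (\ref{equ:level}), the mean of $H(S|I)$ over all the choices is at least
\[ \frac{1}{8\,\#\Sigma}\sum_{a \in {\mathcal B}}\sum_{j \in {\mathcal J}}H(Z_{a,j+1}|{\mathcal F}_{a},Z_{a,j})-Mw . \]
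The result follows from (\ref{equ:han}).
\end{proof}

\subsection{Concatenation}
\begin{defi}
For $w>\nu(g_{0})$, let $\ell(w)$ be the least radius of a ball of $J$, centered at $Id$, that meets at least $\exp(w^{1.92})$ classes modulo $G_{w}$.
\end{defi}
The number $\ell(w)$ is finite, since the powers of $g_{0}$ are pairwise distinct modulo $G_{w}$.
\begin{pro}
\label{pro:jump}
Let $w$ be large and define $w'$ by $(w')^{1.92}=M(w^{1.92}-w^{1.91})$. Then $w' \geq w^{1.002}$ and
\[ \ell(w') \leq M(\ell(w)+w^{1.91}). \]
\end{pro}
\begin{proof}
The first inequality follows from $0.005/1.92>0.002$. Let $A \subset J$ be a set of $\lceil e^{E} \rceil$ elements of length at most $\ell(w)$ that are pairwise distinct modulo $G_{w}$. Let $\Xi=A^{M}$ and write $\xi=(c_{1},\ldots,c_{M})$. Then $ME \leq \log \#\Xi \leq 2ME$.

Put $N=\lceil \log^{3}w \rceil$ and $K_{i}=2qi$, so that $K_{N+1}\omega \leq w\log^{4}w$. For $1 \leq i \leq N+1$ we construct random words
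\[ W_{i}=c_{1}u_{1}c_{2}u_{2} \cdots c_{M}u_{M}, \]
where the $u_{a} \in J \cap G[q]$ depend on $i$ but not on $\xi$, and $|u_{a}| \leq (i-1)w^{1.9}$. We start with $u_{a}=Id$. Let $I_{i}$ be the class of $W_{i}$ modulo $G[K_{i}]$, and let $\eta_{i}=H(\xi|I_{i})$.

Suppose that $W_{i}$ is constructed and $i \leq N$. Let $p_{a}=c_{1}u_{1} \cdots c_{a}u_{a}$. The classes of the $p_{a}$ modulo $G[q]$ determine those of the $c_{a}$. Since $q\omega \geq w$, they determine $\xi$. Apply Proposition \ref{pro:signal} with $I=I_{i}$ and $K=K_{i}$. Let $W'$ be obtained from $W_{i}$ by replacing each $u_{a}$ with $u_{a}y_{a}$. Then
\[ W'=(p_{1}y_{1}p_{1}^{-1}) \cdots (p_{M}y_{M}p_{M}^{-1})\,W_{i}. \]
Hence $W'$ also has class $I_{i}$ modulo $G[K_{i}]$. Since $K_{i+1} \leq 2K_{i}$, Lemma \ref{lem:rules}(b) gives
\[ S=\log(W'W_{i}^{-1}) \mod \g[K_{i+1}]. \]
So the classes of $W_{i}$ and $W'$ modulo $G[K_{i+1}]$ jointly determine $S$. By subadditivity, one of these two classes has conditional entropy at least $H(S|I_{i})/2$ given $I_{i}$. We let $W_{i+1}$ be the corresponding word. Since $I_{i+1}$ determines $I_{i}$,
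\[ \eta_{i+1}=\eta_{i}-H(I_{i+1}|I_{i}) \leq \Bigl(1-\frac{1}{32\,\#\Sigma\,\log w}\Bigr)\eta_{i}+Mw . \]
After $N$ steps we get
\[ \eta_{N+1} \leq 2ME\exp\Bigl(-\frac{\log^{2}w}{32\,\#\Sigma}\Bigr)+NMw \leq Mw^{1.91}. \]
Therefore $H(I_{N+1}) \geq ME-Mw^{1.91}=(w')^{1.92}$. So $W_{N+1}$ takes at least $\exp((w')^{1.92})$ values modulo $G[K_{N+1}]$. These values remain distinct modulo $G_{w'}$, because $w' \geq K_{N+1}\omega$. Their length is at most $M(\ell(w)+Nw^{1.9})$, and $Nw^{1.9} \leq w^{1.91}$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{teo:exp}]
Let $\rho(w)=\ell(w)/w^{1.92}$. Proposition \ref{pro:jump} implies
\[ \rho(w')+1 \leq \frac{\rho(w)+1}{1-w^{-0.01}}. \]
Fix a large $w_{0}$ and define $w_{i+1}=w_{i}'$. Since $w_{i+1} \geq w_{i}^{1.002}$, the series $\sum w_{i}^{-0.01}$ converges. Hence $\rho(w_{i})$ is bounded by a constant $\rho_{\infty}$. The growth function $\gamma$ of $J$ satisfies
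\[ \log \gamma(\ell(w_{i})) \geq w_{i}^{1.92} \geq \ell(w_{i})/\rho_{\infty} \]
for every $i$. The first inequality forces $\ell(w_{i}) \to \infty$. We deduce that the limit of $r^{-1}\log \gamma(r)$ is at least $1/\rho_{\infty}>0$.
\end{proof}

\section{Growth and local intersection theory}
We now prove the results stated in the introduction. Recall that subexponential growth passes to quotients and to finitely generated subgroups.
\begin{proof}[Proof of Theorem \ref{teo:main}]
Suppose that $G$ has subexponential growth. Its group of linear parts is virtually nilpotent by Theorem \ref{teo:mwt}. Consider the countable group $\Gamma=G \cap \diffo$. If it were not solvable, one of its derived groups would have a depth function by Theorem \ref{teo:depth}. Then $G$ would contain a finitely generated group of exponential growth by Theorem \ref{teo:exp}, which is impossible. So $\Gamma$ is solvable and $G$ is virtually solvable. By Theorem \ref{teo:mwt}, $G$ is virtually nilpotent.
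\end{proof}
\begin{proof}[Proof of Theorem \ref{teo:ui}]
The group is virtually nilpotent by Theorem \ref{teo:main}, and Theorem \ref{teo:ribon} applies.
\end{proof}
\begin{proof}[Proof of Corollary \ref{cor:global}]
In the first case, the stabilizer of a point of the finite orbit has finite index. Hence it is finitely generated and has the same type of growth as $G$. By analytic continuation its elements are determined by their Taylor series at that point, so it embeds in $\diffh$. In the second case $G$ is a group of analytic germs on a transversal, and it embeds in $\diffh$ as well. We conclude by Theorem \ref{teo:main}.
\end{proof}
\begin{rem}
Theorem \ref{teo:main} holds for formal diffeomorphisms over any field of characteristic $0$, since the coefficients of a finitely generated group lie in a countable subfield, which embeds in $\C$. It fails in characteristic $p$, already for $n=1$. Indeed every countably based pro-$p$ group embeds in the group of formal diffeomorphisms in one variable over ${\mathbb F}_{p}$ \cite{Camina}, and hence so do Grigorchuk's residually finite $p$-groups of intermediate growth.
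\end{rem}

\end{document}
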